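# Anosov flows on closed 3-manifolds and singularity categories of cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed hyperbolic surface has no line field, but its geodesic flow carries the data needed to define a $\mathbb Z$-graded topological Fukaya category. So does any skew Anosov flow with orientable foliations. We prove that the singularity category of every cusp surface singularity is a category of this kind. The mirror flow comes from a single Dehn surgery on the suspension of the monodromy of the cusp, and the indecomposable objects are its closed orbits with indecomposable local systems. The mirror 3-manifold is hyperbolic exactly when the cusp is not a complete intersection.

Surgery on several orbits gives non-commutative orders over cusps. These include mirrors for all closed hyperbolic surfaces.

## 1. Introduction

The pair-of-pants is mirror to the polynomial $xyz$ [AAEKO], and much of mirror symmetry for surfaces is built from this fact. One way to use it is to glue. Segal [Se] does this along decorated trivalent graphs, and finds that line fields reappear on the B-side as R-charges and twists.

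Another way is to deform. Filling in the three punctures with cone points leads to superpotentials with leading terms $xyz+x^p+y^q+z^r$ [Sei, CHL]. When $1/p+1/q+1/r<1$ this polynomial defines a *cusp singularity*.

Most cusps, however, are not hypersurfaces or even complete intersections. Their singularity categories are not periodic, so they cannot come from a closed hyperbolic surface or orbifold. In this paper we find mirrors for all of them. To do so we have to go up one dimension.

### 1.1 From line fields to flows

The fundamental group of a hyperbolic surface acts on the circle at infinity. An oriented line field amounts to a lift of this action to the real line. A graded geodesic is then a pair of real numbers
$$a<b<za,$$
where $z$ is the deck transformation. The topological Fukaya category of Dyckerhoff and Kapranov [DK] can be written down from this action, by treating each such pair as a rank one matrix factorization.

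For a closed surface there is no lift. But the fundamental group of the unit tangent bundle does act on the line, and the strip of graded geodesics is the orbit space of the geodesic flow. Barbot and Fenley [Ba1, Fe] showed that the orbit space of any *skew* Anosov flow is a strip of the same kind. So the same recipe gives a $\mathbb Z$-graded dg-category $\mathcal F(Y,\varphi)$, generated by the closed orbits of the flow (Section 3). We call it the *topological Fukaya category* of the flow.

### 1.2 Cusp singularities

A cusp is a normal surface singularity whose minimal resolution has a cycle of rational curves as its exceptional divisor. Every cusp has the following description [Hi]. There is a lattice $M\subset\mathbb R^2$ preserved by $A=\operatorname{diag}(\lambda,\lambda^{-1})$, with $\lambda>1$, and the completed local ring is the ring of invariant series
$$R=\mathbb C[[\,M\cap\mathbb R^2_{\ge0}\,]]^A .$$

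Drozd, Greuel and Kashuba [DGK] classified the Cohen–Macaulay $R$-modules by combinatorial data. For the degenerate cusp $xyz=0$, the analogous data has been matched with loops in the pair-of-pants [CJKR]. Keating and Hacking–Keating [Ke, HK] study the other direction of mirror symmetry, with the cusp on the A-side. We know of no previous mirror for the singularity category $D_{sg}(R)$ of a general cusp.

### 1.3 Our results

The matrix $A$ acts on the torus $\mathbb R^2/M$. Its suspension is an Anosov flow, in which the origin traces out a closed orbit.

**Theorem.** *Let $R$ be any cusp singularity. Let $(Y,\varphi)$ be the Anosov flow obtained from the suspension of $A$ by Fried surgery of coefficient one on the orbit of the origin, with the sign fixed in Section 2.1. Then there is a quasi-equivalence of $\mathbb Z$-graded dg-categories*
$$\Theta:\mathcal F(Y,\varphi)\xrightarrow{\ \sim\ }D_{sg}(R).$$
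*It sends the core of the surgery, with holonomy $-1$, to the residue field.*

This is a case of Theorem 5.3. We also prove the following.

- The indecomposable objects on both sides are classified by closed orbits of $\varphi$ with indecomposable local systems. Proposition 5.2 gives the module attached to each one.
- $Y$ is hyperbolic if and only if $R$ is not a complete intersection (Corollary 5.5).
- Surgery on any non-empty finite set of closed orbits, with coefficient one and a common sign, is mirror to an explicit order over $R$. This covers the geodesic flow of every closed oriented hyperbolic surface (Corollary 5.6).

### 1.4 Wall-crossing

The two flows agree away from the surgered orbits. We would like to carry sheaves from one to the other, but they fail to glue around those orbits, by exactly the holonomy $h$ along the orbit.

The same problem arises at a focus-focus singularity of an affine surface. There it is solved by inserting a wall and using the identity $1+h=h(1+h^{-1})$ [KS]. We borrow this idea. Our wall is a whole weak leaf of the surgered orbit, so it is dense in the 3-manifold. Nevertheless each vector feels only finitely many sheets of it, and the corrected sheaves give complete resolutions over $R$.

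### 1.5 An example: the cat map

Let $A$ act on $M$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The cusp is $x^2+y^3+z^7+xyz=0$. The complement of the chosen orbit is the figure-eight knot complement, and the surgery produces the geodesic flow of the $(2,3,7)$ orbifold [De]. So we recover the expected mirror.

Now replace $A$ by $A^5$. The exceptional divisor becomes a cycle of five $(-3)$-curves, and $R$ is not a complete intersection. Its mirror is an Anosov flow on a closed hyperbolic 3-manifold.

### 1.6 Desiderata

Our A-side is defined topologically, as in [DK], and we do not compare it with a category defined by holomorphic curves. It is not the category of [CLMM], where closed orbits also give objects but the morphisms come from Reeb chords.

We also assume throughout that the foliations are orientable, which corresponds to even R-charge in [Se]. Dropping this should lead to quotients of cusps.

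## 2. Background

We work over $\mathbb C$. For points of the plane, $p\le q$ and $p<q$ mean that the inequality holds in both coordinates.

### 2.1 Surgery on a suspension

Put $\Gamma=M\rtimes\langle A\rangle$. The suspension flow has orbit space $\mathbb R^2$ with its $\Gamma$-action, and the weak leaves are the horizontal and vertical lines. Closed orbits correspond to $\Gamma$-orbits in $M_{\mathbb Q}$. No two points of $M_{\mathbb Q}$ share a coordinate. The stabilizer $H_x$ of $x\in M_{\mathbb Q}$ is infinite cyclic, and we write $h_x$ for the generator that expands horizontally.

Fix a non-empty finite set of closed orbits, and let $Z\subset\mathbb R^2$ be the corresponding discrete set. We call its points *marked*, and the horizontal lines through them *walls*.

Fried surgery [Fr] of coefficient one on these orbits gives a flow $\varphi$ on a closed 3-manifold $Y$. It has orientable foliations, and is orbit equivalent to a smooth Anosov flow [Sh]. Let $G=\pi_1(Y)$, and let $\Omega$ be the orbit space of the lifted flow.

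The surgery does not change the complement of the chosen orbits. So a point or path $p$ in $\mathbb R^2\setminus Z$ determines a point or path $\hat p$ in $\Omega$, up to $G$. A marked point $m$ corresponds to a point $\hat m$ over the core of the surgery. We need three known facts.

**(F1) Holonomy** [BI]. Let $p=(s,t)$ and $p'=(s,t')$ with $t<t'$, and assume that no marked point lies on a horizontal or vertical line through them. Parametrize the right half-leaves of $\hat p$ and $\hat p'$ by the abscissa $r>s$ in $\mathbb R^2$. The holonomy from the first to the second, along vertical leaves of $\Omega$, is the composite in order of height of the maps
$$v_m(r)=\begin{cases}r& r\le m_1\\ h_m^{-1}r& r\ge m_1\end{cases}$$
over all $m\in Z$ with $m_1>s$ and $t<m_2<t'$. Surgery of the opposite sign would give $h_m$ here, so this fixes our sign.

**(F2) The strip** [Fe, Ba1]. Surgeries of a common sign on a suspension give a skew flow. This means that both leaf spaces are lines, and that $\Omega$ is the region of their product lying between the graphs of two equivariant homeomorphisms.

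The holonomy in (F1) is defined on the whole half-leaf, because $v_m(r)\le r$ and so each $r$ is moved by finitely many $v_m$. The two graphs are therefore increasing. Using the lower one to identify the leaf spaces, we get
$$\Omega=\{(a,b)\in\mathbb R^2: a<b<za\}.$$
Here $G$ acts on $\mathbb R$ by increasing homeomorphisms, and $z>\mathrm{id}$ is an increasing homeomorphism commuting with $G$.

**(F3) Closed orbits.** Let $x=(\xi,\zeta)\in\Omega$ lie over a closed orbit. Then $Gx$ is closed and discrete, and $x$ is the only such point on either of its leaves. Its stabilizer $H_x$ has a generator $h$ which expands the horizontal leaf. So for $z^{-1}\zeta<a<\xi<b<\zeta$ we have
$$h^ja\to z^{-1}\zeta,\quad h^jb\to\zeta\quad(j\to+\infty),\qquad h^ja,\ h^jb\to\xi\quad(j\to-\infty).$$
Conversely, since $Y$ is compact, a closed discrete $G$-invariant subset of $\Omega$ lies over finitely many closed orbits.

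Call $c\in\mathbb R$ *periodic* if its stabilizer in $G$ is non-trivial. There are countably many such points. Fix a countable dense set $D$ of non-periodic points, invariant under $G$ and $z$. A point of $\Omega$ is *generic* if its coordinates are neither periodic nor in $D$. A point $p\in\mathbb R^2$ is generic if $\hat p$ is. In both planes this excludes countably many leaves.

### 2.2 Flat modules on a cusp

Let $x\in M_{\mathbb Q}$ and let $V$ be a representation of $H_x$. Write $\operatorname{Ind}_{H_x}^\Gamma V=\bigoplus_{y\in\Gamma x}V_y$. For finite-dimensional $V$, let $N(x,V)$ be the $R$-module of $A$-invariant formal series
$$\sum_{y\in\Gamma x,\ y\ge0}v_y\,q^y,\qquad v_y\in V_y^* .$$

These are the Fourier expansions of sections of a flat bundle on the punctured cusp. By Koecher's principle and the theorem on formal functions, $N(x,V)$ is the completion of the reflexive module of all holomorphic sections (see [Hi, Fre]). The same statement for the flat bundle of homomorphisms gives
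$$\operatorname{Hom}_R\big(N(x,V),N(x',V')\big)=\operatorname{Hom}_{H_x}\Big(\bigoplus_{y\in\Gamma x',\ y\ge x}V'_y,\ V\Big).\tag{2.1}$$

Let $\varepsilon$ be the character of $H_m$ with $h_m\mapsto-1$, and put
$$\Lambda=\operatorname{End}_R\Big(\bigoplus_{m\in Z/\Gamma}N(m,\varepsilon)\Big)^{op}.$$
If $Z=M$ then $\Lambda=R$. In general $\Lambda$ is a symmetric $R$-order [IR], and it is a matrix algebra at every non-maximal prime. It has one simple module $k_m$ for each $m\in Z/\Gamma$.

We use the standard consequences [Bu]. The category $D_{sg}(\Lambda)$ is the stable category of those $\Lambda$-modules which are maximal Cohen–Macaulay over $R$. It is Krull–Schmidt, and it is split-generated by the $k_m$. Its dg-model consists of the complexes homotopy equivalent to an acyclic complex $T$ of finitely generated projectives. The corresponding module is $N=\operatorname{coker}(T^{-1}\to T^0)$, and
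$$\operatorname{Hom}_{D_{sg}}(N,k_m)=H^0\operatorname{Hom}_\Lambda(T,k_m).$$

### 2.3 Rectangles

By a *sheaf* on $\mathbb R^2$ or $\Omega$ we mean an equivariant functor from the poset of generic points to vector spaces. The following notions come from the theory of persistence modules [CSGO, BCB].

For a rectangle $Q=[p,q]$ with generic corners, contained in the plane in question, consider
$$F(p)\to F(q_1,p_2)\oplus F(p_1,q_2)\to F(q).$$
Write $\mu_Q(F)$ for the kernel of the first map. We call $F$ *middle exact* if this complex is always exact in the middle. In that case, cutting $Q$ into a piece $Q'$ containing $p$ and a second piece $Q''$ gives an exact sequence
$$0\to\mu_{Q'}(F)\to\mu_Q(F)\to\mu_{Q''}(F)\to0.\tag{2.2}$$
The surjectivity here is middle exactness for $Q'$.

A point is an *atom* of $F$ if $\mu_Q(F)\neq0$ for every rectangle around it. If $F$ is middle exact and $Q$ contains no atom, then $\mu_Q(F)=0$ by (2.2) and compactness.

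## 3. Categories from skew flows

### 3.1 Arcs

The following is an equivariant version of the matrix factorizations of [DK, IT].

Let $\mathcal P$ be the additive category generated by objects $P_c$, for $c\in\mathbb R$, with
$$\operatorname{Hom}(P_c,P_d)=\operatorname{span}\{g\in G: c\le gd\}.$$
The composite of $g$ followed by $g'$ is $gg'$. This is the orbit category of the linearized poset $\mathbb R$, and we say *upstairs* for the poset itself. The map $z$ acts on $\mathcal P$, and $1\in G$ gives a natural transformation $w:\mathrm{id}\to z$.

A matrix factorization is a sequence $X^i\in\mathcal P$ with $X^{i+2}=zX^i$, together with a $z$-periodic map $d$ of degree one satisfying $d^2=w$. With $z$-periodic morphisms these form a pretriangulated $\mathbb Z$-graded dg-category. We write $\operatorname{Hom}^\bullet$ for its morphism complexes and $\operatorname{Hom}$ for their $H^0$.

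Each point $(a,b)\in\Omega$ gives an *arc*
$$[a,b]=(P_a\to P_b\to P_{za}),\qquad [a,b][1]\cong[b,za],$$
with $P_a$ in degree zero. We identify points with arcs. Upstairs, a non-zero closed map $[a,b]\to[a',b']$ exists when $a\le a'$ and $b\le b'$. It is null-homotopic when $b\le a'$ or $za\le b'$. So $\operatorname{Hom}([a,b],[a',b'])$ has basis
$$\{g\in G:\ a\le ga'<b\le gb'<za\}.\tag{3.1}$$
A rectangle in $\Omega$ gives a termwise split exact sequence, and hence a triangle
$$[a,b]\to[a',b]\oplus[a,b']\to[a',b']\to[b,za].\tag{3.2}$$

For non-periodic $c$, and $(a,b)\in\Omega$ with $a,b\notin Gc$, put
$$S_c(a,b)=\operatorname{Hom}(P_c,P_b)/\operatorname{Hom}(P_c,P_a)=\mathbb C[\,Gc\cap(a,b)\,].$$
This is covariant and equivariant in $(a,b)$. It is contravariant in $P_c$, and $w$ acts by zero. So a matrix factorization $X$ with non-periodic terms gives a complex $S(X)$, whose term of degree $i$ comes from $X^{1-i}$.

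If $X$ is an iterated cone of arcs, then the natural map
$$\operatorname{Hom}^\bullet(X,[a,b])\to S(X)(a,b)\tag{3.3}$$
is a quasi-isomorphism. Indeed for $X=[c,d]$, both sides have cohomology upstairs in degree zero exactly when $c<a<d<b<zc$, and the map matches the generators. The general case follows by shifts and cones.

### 3.2 Closed orbits

Let $x=(\xi,\zeta)$ and $h$ be as in (F3). Let $V$ be a finite-dimensional representation of $H_x$, that is, a local system on the closed orbit. Choose non-periodic $a,b$ with $z^{-1}\zeta<a<\xi<b<\zeta$, and put
$$B(x,V)=\operatorname{Cone}\Big([a,b]\otimes V\xrightarrow{\ 1\otimes1-h^{-1}\otimes h\ }[a,hb]\otimes V\Big).$$

**Lemma 3.1.**

1. *For an iterated cone $X$ of arcs with non-periodic ends, there are natural quasi-isomorphisms*
$$\operatorname{Hom}^\bullet(X,B(x,V))\simeq\operatorname{Hom}^\bullet(X,[\xi,\zeta])\otimes_{H_x}V\simeq S(X)(x)\otimes_{H_x}V.$$
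2. *The sheaf $p\mapsto\operatorname{Hom}(B(x,V),p)$ on $\Omega$ is induced from the $H_x$-equivariant sheaf which equals $V^*$ on the open lozenge $\{x<p<x[1]\}$ and zero elsewhere.*

*Proof.* Upstairs, the map defining the cone consists of the translates of two telescopes,
$$\bigoplus_{j\in\mathbb Z} P_{h^ja}\otimes V\to\bigoplus_{j\in\mathbb Z} P_{h^ja}\otimes V,\qquad \bigoplus_{j\in\mathbb Z} P_{h^jb}\otimes V\to\bigoplus_{j\in\mathbb Z} P_{h^{j+1}b}\otimes V.$$

Apply $\operatorname{Hom}(P_c,-)$ with $c$ non-periodic. Both maps become injective. By (F3) their cokernels are $V$ when $c<\xi$, respectively $c<\zeta$, and are zero otherwise. This gives the first quasi-isomorphism in (1). The second follows from (3.3), since the complexes involved are free over $\mathbb C[H_x]$.

By Yoneda's lemma, $B(x,V)$ is therefore independent of $(a,b)$. For (2) we may take $a,b\in D$.

Apply $S(-)(a',b')$ to the telescopes, for generic $(a',b')$. Each map becomes an invertible diagonal term plus a term lowering the position in $\mathbb R$, so it is injective. It is bijective unless the descending tail of the sequence stays in $(a',b')$, and then its cokernel is $V^*$. The two tails converge to $z^{-1}\zeta$ and $\xi$. The differential between two consecutive non-zero cokernels is an isomorphism.

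So the cokernels form the upstairs complex $S([z^{-1}\zeta,\xi])\otimes V^*$. The cone shifts this to $S([\xi,\zeta])\otimes V^*$, which proves (2). ∎

The proof shows that the obvious map between the cones for $(a,b)\le(a',b')$ is a homotopy equivalence. Part (1) also gives $B(x,V)[1]\cong B(x[1],V)$.

**Definition 3.2.** $\mathcal F=\mathcal F(Y,\varphi)$ is the full dg-subcategory of iterated cones of shifts of the objects $B(x,V)$, built using $a,b\in D$.

### 3.3 Finiteness

**Lemma 3.3.** *Let $X\in\mathcal F$.*

1. *For generic $p<q$ in $\Omega$, the canonical morphism $p\to q$ induces maps of finite rank on $\operatorname{Hom}(X,-)$ and on $\operatorname{Hom}(-,X)$.*
2. *$\operatorname{Hom}(X',X)$ is finite-dimensional for all $X'\in\mathcal F$.*
3. *The sheaf $\operatorname{Hom}(X,-)$ on $\Omega$ is middle exact, and its atoms lie over finitely many closed orbits.*

*Proof.* (1) Write $p=(a,b)$ and $q=(a',b')$, and first let $X=B(x,V)$. By Lemma 3.1, the two ranks count the translates of $x$ in
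$$[z^{-1}b',a]\times[a',b]\qquad\text{and}\qquad[a',b]\times[b',za],$$
with multiplicity $\dim V$. Since $p<q$ these are compact subsets of $\Omega$, so the counts are finite.

The property passes to cones by the usual ghost argument. Factor the morphism as $p\to p'\to q$ with $p<p'<q$. In a ladder of three exact rows, if the outer vertical maps have finite rank then so does the composite of the two middle ones.

(2) We may take $X'=B(x,V)$. Build it from three strictly increasing generic choices of $(a,b)$. By (1) and the same ladder argument, the comparison map from the first model to the third has finite rank on $\operatorname{Hom}(-,X)$. It is also an isomorphism.

(3) Middle exactness follows from (3.2). That triangle also shows that $\mu_Q$ is the image of the map induced by $[a',b'][-1]\to[a,b]$. This morphism strictly increases both coordinates, so $\mu_Q$ is finite-dimensional by (1). By (2.2) the atoms then form a closed discrete invariant set, and (F3) applies. ∎

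## 4. The mirror functor

### 4.1 Sheaves on the plane

A sheaf $F$ on $\mathbb R^2$ is *torsion* if every element dies when moved far enough to the right, and also when moved far enough up. The ring $R$ acts on torsion sheaves, with $q^u$ acting by $F(p)\to F(p+u)\cong F(p)$. For any point $x$, put $F_x=\varinjlim_{p<x}F(p)$.

For $x\in M_{\mathbb Q}$ and any representation $V$ of $H_x$, define
$$I_{x,V}(p)=\bigoplus_{y\in\Gamma x,\ y>p}V_y ,$$
with projections as structure maps. This sheaf is torsion and middle exact. For torsion $F$ we have
$$\operatorname{Hom}(F,I_{x,V})=\operatorname{Hom}_{H_x}(F_x,V),\tag{4.1}$$
because an element of $F(p)$ survives in $F_y$ for only finitely many $y\in\Gamma x$.

Put $I=\bigoplus_{m\in Z/\Gamma}I_{m,\varepsilon}$. Comparing (4.1) with (2.1) gives $\operatorname{End}(I)=\Lambda$. So every sheaf $F$ gives a $\Lambda$-module
$$F^\dagger=\operatorname{Hom}(F,I).$$
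This functor is a duality between finite sums of the $I_{m,\varepsilon}$ and finitely generated projective $\Lambda$-modules.

**Lemma 4.1.** *Let $F$ be torsion and middle exact. Suppose its atoms lie in a finite union $Z'$ of $\Gamma$-orbits in $M_{\mathbb Q}$.*

1. *The spaces $\mu_Q(F)$ with $Q\cap Z'=\{x\}$ are all identified with one $H_x$-submodule $V_x(F)\subset F_x$.*
2. *A morphism of such sheaves is invertible if it is invertible on every $V_x$.*
3. *$F_x/V_x(F)$ is a free $\mathbb C[H_x]$-module, and $F\cong\bigoplus_{x\in Z'/\Gamma}I_{x,V_x(F)}$.*

*Proof.* Part (1) follows from (2.2) by shrinking $Q$. By (2.2) again, a morphism as in (2) is invertible on every $\mu_Q$. This suffices, because $F(p)$ is the union of the $\mu_{[p,q]}(F)$. Neither argument uses equivariance.

Choose a linear retraction $F_y\to V_y(F)$ for every $y\in Z'$. Let $\mathbb C_{<y}$ be the constant functor on $\{p<y\}$, extended by zero. The retractions give a non-equivariant morphism
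$$F\to\bigoplus_{y\in Z'} V_y(F)\otimes\mathbb C_{<y},$$
which is invertible by (2). Hence $F_x\cong\bigoplus_{y\ge x}V_y(F)$.

There is no non-zero map $\mathbb C_{<y}\to\mathbb C_{<y'}$ unless $y'\le y$. So $H_x$ preserves the filtration of $F_x$ by the area $(y_1-x_1)(y_2-x_2)$, and it permutes the summands of each graded piece. Only finitely many $H_x$-orbits have area below a given bound. The piece of area zero is $V_x(F)$. All the other pieces are free, since $H_x$ acts freely on the points $y\ne x$.

So $F_x/V_x(F)$ is free. We may therefore choose the retractions equivariantly, which proves (3). ∎

### 4.2 Wall-crossing

Let $c\in D$. Let $D_c\subset\mathbb R$ be the set of abscissae of the vertical lines in $\mathbb R^2$ that lie over the same weak leaf as $c$. The basis of $S_c(a,b)$ consists of the translates of that leaf crossing the right half-leaf of $(a,b)$. So for generic $p=(s,t)$ we can put
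$$F_c(p)=S_c(\hat p)=\mathbb C[\,D_c\cap(s,\infty)\,].$$
Write $e_r$ for the basis vectors, with $e_r=0$ when $r<s$. The horizontal maps of $S_c$ are truncations, and its vertical maps are given by (F1). These do not commute around a marked point, so we correct the vertical ones.

Suppose a generic vertical line meets the wall of $m$ at the point $u$. One of $h_m^{\pm1}$, say $h'$, moves $u$ to the right. The segment from $u$ to $h'u$ avoids $m$, so it defines an endomorphism
$$\iota_m:S_c(\hat u)\to S_c(\widehat{h'u})\cong S_c(\hat u).$$
**We insert the operator $1+\iota_m$ each time we cross a wall.**

In the coordinates just below the wall, $\iota_m e_r=e_{h'^{-1}r}$. If $m_1<s$ then $h'=h_m$, and the uncorrected crossing is the identity. If $m_1>s$ then $h'=h_m^{-1}$, and the uncorrected crossing is $v_m$. In both cases the corrected crossing is
$$1+\theta_m,\qquad \theta_m e_r=e_{\min(h_mr,\ h_m^{-1}r)}.\tag{4.2}$$
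For instance, when $s<m_1<r$ we have $v_m(e_r+e_{h_mr})=e_{h_m^{-1}r}+e_r$.

We also have the estimate
$$\min(h_mr,h_m^{-1}r)\le r-(1-\lambda^{-1})\,|r-m_1|.\tag{4.3}$$
So on $\mathbb C[D_c\cap(s,s')]$, and within a bounded range of heights, all but finitely many $\theta_m$ vanish. Hence the ordered product of the operators (4.2), over all walls between two heights, is well defined. This is our corrected vertical map. It is injective, because each $\theta_m$ strictly lowers $r$.

Formula (4.2) does not involve $s$, so the corrected vertical maps commute with truncation. Therefore $F_c$ is a sheaf on $\mathbb R^2$.

On any finite set of vectors, a corrected map is a finite sum of composites of structure maps of $S_c$. So every morphism of $\mathcal P$ still acts by a morphism of sheaves. For $X\in\mathcal F$ we obtain a complex of sheaves $F(X)$ with
$$H^iF(X)(p)=\operatorname{Hom}(X,\hat p[i]).\tag{4.4}$$
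Finally, put
$$F_c^\infty(s,t)=\varinjlim_{t'\to\infty}F_c(s,t'),\qquad J_c=F_c^\infty/F_c .$$
These give complexes $F^\infty(X)$ and $J(X)$ in the same way.

**Lemma 4.2.** *$J_c$ is a direct sum of copies of the sheaves $I_{m,\varepsilon}$. For each $m\in Z$:*

1. *$V_m(J_c)\cong S_c(\hat m)/(1+h_m)$, naturally in $P_c$.*
2. *$(F_c^\infty)_m$ is free over $\mathbb C[H_m]$, and every $H_m$-map from it to $\varepsilon$ factors through $(J_c)_m$.*

*Proof.* The sheaf $J_c$ is torsion, and its structure maps are surjective. The kernel of a vertical map of $J_c$ is the cokernel of the corresponding map of $F_c$.

Take $Q=[s,s']\times[t,t']$ and apply the snake lemma to the vertical maps on
$$0\to\mathbb C[D_c\cap(s,s')]\to F_c(s,\cdot)\to F_c(s',\cdot)\to0.$$
We find that $J_c$ is middle exact, and that $\mu_Q(J_c)$ is the cokernel of $\prod(1+\theta_m)$ on $\mathbb C[D_c\cap(s,s')]$. If $m_1\notin[s,s']$, then $\theta_m$ is nilpotent on this space by (4.3). So all atoms of $J_c$ are marked, and Lemma 4.1 applies.

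Let $Q$ be a small rectangle around $m$. By (4.3) only the factor $1+\theta_m$ is non-trivial. It is invertible on the part to the left of $m_1$, where $\theta_m$ is locally nilpotent. On the part to the right it equals $1+h_m^{-1}$. Put
$$U=\mathbb C[D_c\cap(m_1,\infty)]=S_c(\hat m),$$
a free $\mathbb C[H_m]$-module. Then $V_m(J_c)=U/(1+h_m)$, which is a sum of copies of $\varepsilon$.

Each vector is unaffected by all other walls sufficiently close to the wall of $m$. So $(F_c)_m$ is a copy of $U$ placed just below that wall. The preimage $U'\subset(F^\infty_c)_m$ of $V_m(J_c)$ is a copy of $U$ placed just above it. These identifications use only structure maps of $S_c$, so they are natural in $P_c$. This proves (1).

Now $(F_c)_m=(1+h_m^{-1})U'$, and this is killed by every map to $\varepsilon$. Moreover $(F^\infty_c)_m/U'=(J_c)_m/V_m(J_c)$ is free by Lemma 4.1. This proves (2). ∎

**Lemma 4.3.** *The complex $F^\infty(X)$ is acyclic. Hence $H^{i-1}J(X)\cong H^iF(X)$.*

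*Proof.* By shifts and cones, it suffices to consider $H^0$ for an arc $X$ with ends in $D$. We must show that every class in $H^0F(X)(p)$ dies when moved far enough up.

A basis vector corresponds to a translate $[c,d]$ of $X$ whose lozenge contains $\hat p$. Let $\Pi\subset\Omega$ be the compact rectangle from $\hat p$ to $(d,zc)$. Expand the product of the operators $1+\iota_m$. Each term is transport along a monotone path in $\Omega$, which runs vertically except for horizontal detours from $\hat u$ to $\widehat{h'u}$. The term is zero once the path leaves $\Pi$.

We claim that only finitely many horizontal leaves carry a detour inside $\Pi$. Such a leaf meets the left side of $\Pi$. It therefore corresponds to the wall of some $m$, crossing a fixed bounded vertical segment above $p$. By (F1), its part inside $\Pi$ has Euclidean length at most that of the bottom side of $\Pi$. Either this part contains $m$, or it contains two points differing by $h_m$ and (4.3) bounds its distance from $m$. So $m$ lies in a bounded region, which proves the claim.

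A monotone path crosses each horizontal leaf at most once. So there are only finitely many possible sequences of detours inside $\Pi$. After its last detour each path is vertical, and it leaves $\Pi$ at a finite height. ∎

### 4.3 The functor

Both $X\mapsto J(X)$ and $\dagger$ are contravariant dg-functors. Define
$$\Theta(X)=J(X)^\dagger,$$
and put $\gamma_m=B(\hat m,\varepsilon)$.

**Proposition 4.4.** *$\Theta$ is a dg-functor from $\mathcal F$ to $D_{sg}(\Lambda)$. There is an isomorphism, natural in $X$,*
$$\operatorname{Hom}(X,\gamma_m)\cong\operatorname{Hom}_{D_{sg}}(\Theta X,k_m).$$

*Proof.* By (4.1) and Lemma 4.2(2),
$$\Theta(X)=\bigoplus_{m\in Z/\Gamma}\operatorname{Hom}_{H_m}\big(F^\infty(X)_m,\varepsilon\big).$$
Each $F^\infty(X)_m$ is an acyclic complex of free modules over a principal ideal domain, so it is contractible. Hence $\Theta(X)$ is acyclic.

By Lemmas 4.2(1) and 3.1(1), the complex $W_m=V_m(J(X))$ is naturally quasi-isomorphic to $\operatorname{Hom}^\bullet(X,\gamma_m)$. By Lemma 3.3(2), its cohomology is finite-dimensional in each degree.

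Choose a complement $C_m^i$ to the cycles in $W_m^i$, and a corresponding summand $C^i=\bigoplus_m I_{m,\varepsilon}\otimes C^i_m$ of $J(X)^i$. Choose a finite summand $J_{\min}^i$ representing the cohomology in the same way. The map
$$C^{i-1}\oplus J^i_{\min}\oplus C^i\to J(X)^i,$$
given by $d$ on the first term, is invertible by Lemma 4.1(2). So $C\oplus dC$ is a contractible, termwise split subcomplex.

It follows that $J(X)$ is homotopy equivalent to a complex $J_{\min}$ of finite sums of the $I_{m,\varepsilon}$. Thus $\Theta(X)$ is homotopy equivalent to the acyclic complex $T=J_{\min}^\dagger$ of finitely generated projectives.

Finally, $k_m=V_m(I)$. Evaluation gives a natural map $W_m\to\operatorname{Hom}_\Lambda(J(X)^\dagger,k_m)$. It is an isomorphism for $J_{\min}$, so it is a quasi-isomorphism for $J(X)$. ∎

## 5. The equivalence

### 5.1 The mirror of a closed orbit

Let $X\in\mathcal F$, with $J_{\min}$ and $T$ as above. Put
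$$K=\operatorname{coker}(J_{\min}^{-2}\to J_{\min}^{-1}).$$
Then $K^\dagger=\ker(T^1\to T^2)$ is the Cohen–Macaulay module representing $\Theta X$. By Lemma 4.3 there is an exact sequence
$$0\to\mathcal H\to K\to J^0_{\min},\qquad\mathcal H=H^0F(X).\tag{5.1}$$
Since $T^0\to K^\dagger$ is surjective, every morphism $K\to I$ factors through $J^0_{\min}$.

Call a rectangle $Q$ around a point $y$ *thin* if, for every marked point $m\ne y$ whose wall meets $Q$, the detour defining $\iota_m$ passes the right side of $Q$. By (4.3), all sufficiently small rectangles around $y$ are thin.

Consider an element of $\mathcal H$ that dies on moving horizontally across a thin $Q$. It is killed by all these $\iota_m$. So on such elements, the corrected and uncorrected vertical maps can differ only at the wall of $y$, and only when $y$ is marked.

**Proposition 5.1.** *$K$ is a finite direct sum of sheaves $I_{x,V}$ with $V$ finite-dimensional.*

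*Proof.* The sheaf $K$ is torsion. It is the quotient of a middle exact sheaf by a subsheaf with surjective structure maps, so it is middle exact.

Let $y\notin Z$, and let $Q$ be a thin rectangle around $y$ that misses $Z$. By (5.1), $\mu_Q(K)=\mu_Q(\mathcal H)$. By thinness, this equals $\mu_{\hat Q}$ of the sheaf $\operatorname{Hom}(X,-)$ on $\Omega$. So by Lemma 3.3(3), the atoms of $K$ lie in $Z$ together with finitely many further orbits in $M_{\mathbb Q}$. Lemma 4.1 now gives the decomposition.

For a summand $I_{x,V}$, choose $m\in Z$ and $y\in\Gamma x$ with $y>m$. By (4.1), restriction gives a surjection $I_{x,V}^\dagger\to V_y^*$. It vanishes on $\mathfrak m_R^jI_{x,V}^\dagger$ for large $j$. Since $K^\dagger$ is finitely generated, $V$ is finite-dimensional. ∎

The two flows have the same set of closed orbits, so we use the same letter for corresponding points of $\mathbb R^2$ and $\Omega$.

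**Proposition 5.2.** *We have*
$$\Theta\big(B(x,V)[-1]\big)\cong I_{x,V^\sharp}^\dagger.$$
*Here $V^\sharp=V^*$, except that when $x$ is marked each Jordan block with eigenvalue $-1$ is lengthened by one. In particular $\Theta(\gamma_m)\cong k_m$.*

*Proof.* Let $X=B(x,V)[-1]$. For $y\in M_{\mathbb Q}$, put $V_y(\mathcal H)=\mathcal H_y\cap V_y(K)$. By Lemma 3.1(2), $\mathcal H(p)$ is a sum of copies of $V^*$. There is one copy for each translate of $x$ that is the top right corner of a lozenge containing $\hat p$.

Take a small thin rectangle $Q$ around $y$. An element of $\mu_Q(\mathcal H)\subset\mu_Q(K)$ dies under every horizontal move past $y$. So it involves only corners on or to the left of the vertical leaf of $\hat y$. The corners to the left contribute nothing to $\mathcal H_y$. By (F3), the only possible corner on the leaf is $\hat y$ itself.

Conversely, a summand with corner $\hat y$ dies under both moves across $Q$, because the only possible correction $\iota_y$ preserves that summand. Hence $V_y(\mathcal H)$ is $V^*$ if $y\in\Gamma x$, and zero otherwise.

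Now use (5.1). If $y$ is not marked, then $V_y(\mathcal H)=V_y(K)$. If $y$ is marked, every $H_y$-map $V_y(K)\to\varepsilon$ comes from a morphism $K\to I$, so it factors through $V_y(J^0_{\min})$. Thus $V_y(\mathcal H)$ is the common kernel of all such maps, namely
$$V_y(\mathcal H)=(1+h_y)V_y(K).$$
This determines $V_y(K)$ up to copies of $\varepsilon$. Those contribute only projective summands to $K^\dagger$, so the first claim follows.

In particular $\Theta(\gamma_m[-1])$ is $E=I_{m,V_2}^\dagger$, where $V_2$ is the non-split self-extension of $\varepsilon$. Write $\Lambda_m=I^\dagger_{m,\varepsilon}$, the projective cover of $k_m$.

For $m'\in Z$, the $H_{m'}$-module $(I_{m,\varepsilon})_{m'}$ is free, apart from one summand $\varepsilon$ when $m'\in\Gamma m$. So (4.1) gives an exact sequence
$$0\to\Lambda_m\to E\to\Lambda_m\to\operatorname{Ext}^1_{H_m}(\varepsilon,\varepsilon)=\mathbb C.$$
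The last map is non-zero because $V_2$ does not split, so its image is $k_m$. Hence $E\cong k_m[-1]$ in $D_{sg}(\Lambda)$. ∎

### 5.2 The main theorem

**Theorem 5.3.** *For any non-empty finite set of surgered orbits, the functor*
$$\Theta:\mathcal F(Y,\varphi)\to D_{sg}(\Lambda)$$
*is a quasi-equivalence. Every object is uniquely a finite direct sum of objects $B(x,V)$, where $x$ runs over closed orbits and $V$ over indecomposable local systems.*

*Proof.* Since $D_{sg}(\Lambda)$ is idempotent complete, we can extend $\Theta$ to the idempotent completion $\mathcal F^\pi$.

By Yoneda's lemma, the isomorphism of Proposition 4.4 has the form $f\mapsto e\circ\Theta(f)$, for some $e:\Theta\gamma_m\to k_m$. By Proposition 5.2 there is an isomorphism $\Theta\gamma_m\to k_m$, and it must be of this form. So $e$ is a split epimorphism between isomorphic objects of a Krull–Schmidt category. Hence $e$ is invertible.

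It follows that $\Theta$ is bijective on $\operatorname{Hom}(X,X')$ for all $X\in\mathcal F^\pi$ and all $X'$ in the thick subcategory generated by the $\gamma_m$. The $k_m$ split-generate $D_{sg}(\Lambda)$, so $\Theta$ is an equivalence on this subcategory.

Given any $X$, choose $X'$ in the subcategory with $\Theta X\cong\Theta X'$. The isomorphism comes from a morphism $X\to X'$, whose cone $X''$ has $\Theta X''=0$. Since $\dagger$ is a duality on the terms of $J_{\min}$, the complex $J(X'')$ is contractible. By Lemma 4.3 and (4.4), $X''$ has no morphisms to any generic arc. But every $B(x,V)$ can be built from generic arcs, so $X''=0$. Thus $\mathcal F^\pi\simeq D_{sg}(\Lambda)$.

By Propositions 5.1 and 5.2, every object of $\mathcal F$ is a sum of objects $B(x,V)$ with $V$ indecomposable. We check that these have local endomorphism rings.

An endomorphism of $K^\dagger$ extends to the complete resolution $T$, so it comes from an endomorphism of $K$. Hence $\operatorname{End}(I_{x,V^\sharp}^\dagger)$ is a quotient of $\operatorname{End}(I_{x,V^\sharp})^{op}$. The latter is local by Lemma 4.1(2), since $V^\sharp$ is indecomposable.

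By Krull–Schmidt, summands of sums of these objects are again such sums. So $\mathcal F\simeq\mathcal F^\pi$, and the decomposition is unique. Finally, Lemma 3.1(2) shows that $B(x,V)$ is non-zero, and recovers the orbit and $V$ from it. ∎

**Remark 5.4.** For $Z=M$, the module $I_{x,V}^\dagger$ is $N(x,V)$ with $V$ twisted by the sign character of $\langle A\rangle$. So the proof shows in passing that every reflexive module on a cusp comes from a flat bundle. This was conjectured by Behnke, and the rank one case is due to Némethi and Romano-Velázquez.

### 5.3 Hyperbolic mirrors

**Corollary 5.5.** *Let $Z=M$. Then $Y$ is hyperbolic if and only if $R$ is not a complete intersection.*

*Proof.* The manifold $Y$ is closed, orientable and aspherical. By geometrization, it is hyperbolic exactly when $G$ contains no $\mathbb Z^2$.

We claim that $G$ contains $\mathbb Z^2$ exactly when $gx=x[n]$ for some $x$ over a closed orbit, some $g\in G$ and some $n\ne0$. Given such a relation, $g^2$ commutes with $H_x$ and together they generate $\mathbb Z^2$. Conversely, in a skew flow every $\mathbb Z^2$ preserves a chain of lozenges [Ba2], whose corners are the points $x[n]$. Point stabilizers are cyclic, so it acts on this chain non-trivially and with non-trivial kernel. This proves the claim.

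By Theorem 5.3, $G$ therefore contains $\mathbb Z^2$ exactly when $D_{sg}(R)$ has a non-zero periodic object. A singular complete intersection has modules of complexity one, and these give periodic objects [Av].

If $R$ is not a complete intersection, its multiplicity $e$ is at least $5$ and equals its embedding dimension [La]. An Artinian reduction of $R$ is then Gorenstein with Hilbert function $(1,e-2,1)$. So the Betti numbers of any module eventually satisfy
$$\beta_{i+1}+\beta_{i-1}=(e-2)\beta_i$$
by [Sj]. Summing over a period shows that no positive periodic sequence does this. ∎

### 5.4 Closed surfaces

The geodesic flow of a closed oriented hyperbolic surface $\Sigma$ of genus $g$ has a Birkhoff section of genus one with $4g+4$ boundary orbits. This section presents the flow as a surgery, with coefficient one and a common sign, on $4g+4$ closed orbits of the suspension of a hyperbolic matrix with positive eigenvalues [Fr, Ha]. Reflecting one coordinate of $\mathbb R^2$ if necessary, we can arrange that the sign is ours. So Theorem 5.3 gives:

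**Corollary 5.6.** *The topological Fukaya category of the geodesic flow of $\Sigma$ is quasi-equivalent to $D_{sg}(\Lambda)$, where $\Lambda$ is a symmetric order with $4g+4$ simple modules over a cusp singularity.*

Here $z$ lies in $G$, as the class of the circle fibre, so the category is 2-periodic. In the hyperbolic examples of Corollary 5.5 no non-zero object is periodic.
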